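\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\Time}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Pr}{\mathbb P}

\title{Random $k$-SAT Can Be Refuted Faster than the Kikuchi Trade-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that refutes random $k$-SAT formulas with $n(n/\ell)^{k/2-1}$ clauses in time $n^{\ell/(\log \ell)^{1/2-o(1)}}$, for every $k\ge 3$ and $\log n\le \ell\le n^{1-\Omega(1)}$. Earlier algorithms at this density, based on sum-of-squares or Kikuchi matrices, take time $n^{\Theta(\ell)}$. Our algorithm replaces the spectral certificate by a new one, made of even covers of length about $\ell$ rather than $\ell\log n$. These covers are short enough to be listed by the tensor contraction method behind the recent subexponential algorithms for SAT. The certificate is sound even when every cover is expected to contain polynomially many violated parities. As an application of the same tools, we solve planted noisy $k$-XOR exactly, at constant noise and with the same density and running time, for $\log n\le\ell\le n^{k/(k+2)-\Omega(1)}$.
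\end{abstract}

\section{Introduction}
A random $k$-SAT formula with $m$ clauses on $n$ variables is obtained by drawing each of its $km$ literals independently and uniformly. When $m/n$ exceeds a constant, the formula is unsatisfiable with high probability. A \emph{refutation algorithm} must report this for most formulas, and must never report it for a satisfiable one.

Polynomial-time refutation is known from about $n^{k/2}$ clauses. Below that, the known algorithms all lie on one curve. Write
\[
m_\ell=\left\lceil n\,(n/\ell)^{k/2-1}\right\rceil .
\]
Raghavendra, Rao and Schramm~\cite{RRS17} showed that $m_\ell\cdot\mathrm{polylog}(n)$ clauses can be refuted in time $n^{O(\ell)}$. Kikuchi matrices~\cite{WEM19,Has20} simplified this result and extended it to semirandom formulas~\cite{GKM22,HKM23}. The same curve was then reached for planted problems~\cite{BHLM25,Mao26,Kot26}. Most recently, Schmidhuber and Hastings~\cite{SH26} removed all logarithmic losses and proved matching lower bounds for low-degree polynomials. So $O(m_\ell)$ constraints and time $n^{O(\ell)}$ is the state of the art, and it has been conjectured to be the true trade-off (see~\cite{SH26}).

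We prove that the exponent can be reduced to $o(\ell)$.

\begin{theorem}[Refuting Random $k$-SAT in Time $n^{o(\ell)}$]\label{thm:main}
Fix $k\ge3$ and $\gamma,\zeta>0$, and let $\log n\le \ell\le n^{1-\gamma}$. There is a deterministic algorithm that takes a $k$-SAT formula with $m=m_\ell$ clauses, runs in time
\begin{equation}\label{eq:time}
n^{O\left(\ell\,(\log\log \ell)^{7/2}/\sqrt{\log \ell}\right)}=n^{\ell/(\log\ell)^{1/2-o(1)}},
\end{equation}
and accepts or rejects, with the following guarantees.
\begin{enumerate}
\item If it accepts, then every assignment violates at least $n^{-\zeta}m$ clauses.
\item It accepts a random formula with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

\paragraph{Concrete instantiations:}
Take random $3$-SAT with $n^{3/2-\delta}$ clauses, where $0<\delta<1/2$. Then $\ell=n^{2\delta}$, and the running time drops from $\exp(O(n^{2\delta}\log n))$ to $\exp(n^{2\delta}(\log n)^{1/2+o(1)})$. With $n^{3/2}/\sqrt{\log n}$ clauses, it drops from $n^{O(\log n)}$ to $n^{o(\log n)}$. Equivalently, for a fixed time budget $n^{\ell}$, the number of clauses needed falls by a factor $(\log \ell)^{(k-2)/4-o(1)}$.

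\paragraph{Degree vs Running Time:}
The known lower bounds for these problems concern \emph{degree}. They apply to low-degree polynomials~\cite{Mao26,SH26} and, with a logarithmic loss, to sum-of-squares~\cite{KMOW17}. We contradict none of them, since the polynomials we evaluate have degree larger than $\ell$. What fails is the further inference that degree $\ell$ must cost time $n^{\Omega(\ell)}$.

\paragraph{Witnesses vs Algorithms:}
Feige, Kim and Ofek~\cite{FKO06} showed that random $3$-SAT with $O(n^{1.4})$ clauses has short witnesses of unsatisfiability. These combine Feige's XOR principle~\cite{Fei02} with many nearly disjoint even covers. Our certificate starts from the same two ingredients. Their soundness argument needs a typical cover to contain no violated parity, which for $k=3$ restricts it to $\ell\lesssim n^{1/5}$. Ours has no such restriction. Gaussian elimination finds even covers in polynomial time (see~\cite{Ban26}), but the known constructions have length about $\sqrt{n\ell}$, which is too long for our purpose.

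\paragraph{Connections to Subexponential Algorithms for SAT:}
OpenAI~\cite{Ope26} and Anthropic~\cite{Ant26} recently announced $2^{o(n)}$-time algorithms for worst-case $3$-SAT. Run directly on our formulas, these take time $2^{n^{1-o(1)}}$, far more than $n^{\ell}$. We use instead an underlying result, \cite[Theorem~D.1]{Ope26}: a Boolean tensor network with $K$ wires and degree at most $K^{9/10}$ can be contracted in time $2^{O(K/\sqrt{\log K})}$ (see also~\cite{SS26,KKN26}). To keep this paper independent of those manuscripts, we prove the slightly weaker form that we need (Theorem~\ref{thm:contract}). We claim no novelty for that statement.

\begin{remark}[Limitations]
Theorem~\ref{thm:main} certifies an $n^{-\zeta}$ fraction of violated clauses for every fixed $\zeta>0$, and not a constant fraction. It needs a random hypergraph and $\ell\ge\log n$. We do not know whether time $n^{o(\ell)}$ is possible for strong refutation or for semirandom formulas.
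\end{remark}

\subsection{Application to Solving Planted $k$-XOR}
In planted noisy $k$-XOR, also called sparse LPN, there is a hidden $x^*\in\{\pm1\}^n$. Each equation consists of a uniformly random tuple $C\in[n]^k$ and a sign that equals $\prod_{a}x^*_{C(a)}$ with probability $1/2+\eta$, all independently. Kothari~\cite{Kot26} showed that, for even $k$, the degree-$2\ell$ sum-of-squares relaxation is exact given $O(m_\ell\log n)$ equations. He derived this from a spectral approximation theorem for Kikuchi graphs. We recover $x^*$ faster than that relaxation, or the Kikuchi matrix, can be written down.

\begin{theorem}[Solving Planted $k$-XOR in Time $n^{o(\ell)}$]\label{thm:planted}
Fix $k\ge3$, $\gamma>0$ and $0<\eta\le1/2$, and let $\log n\le\ell\le n^{k/(k+2)-\gamma}$. There is a randomized algorithm that takes $m_\ell$ equations, runs in time~\eqref{eq:time}, and with probability $1-o(1)$ outputs $x^*$ (up to a global sign if $k$ is even).
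\end{theorem}

Estimators that sum over even covers were used by Mao~\cite{Mao26} and by Babakhani et al.~\cite{BFKCS26}. The classical quadratic speedup~\cite{GHOS25} and the quantum quartic speedup~\cite{SOKB25} improve the constant in the exponent $\Theta(\ell)$. A recent preprint on decoding sparse LPN~\cite{LPN26} also cites the new SAT algorithms. We have not compared its guarantees with Theorem~\ref{thm:planted}, and we regard Theorem~\ref{thm:main} as our main contribution.

\subsection{Proof Idea}
By the XOR principle, an assignment that satisfies a random formula also satisfies all but a polynomially small fraction of an associated system of parity equations. So it is enough to refute near-satisfiability of random $k$-XOR.

One might try to speed up the Kikuchi certificate itself. That certificate amounts to a signed count of closed walks of length $\ell\log n$, and each step names variables using $\log n$ bits. The resulting tensor network has $\ell\log^2 n$ wires, so saving a factor $\sqrt{\log n}$ does not even recover the bound $n^{O(\ell)}$. We need a certificate made of much shorter objects.

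\paragraph{Short Covers Can Be Listed Quickly:}
A random hypergraph with $m_\ell$ edges already has even covers of length $L$ slightly above $\ell$. That $L$ hyperedges form an even cover can be checked by a three-stage routing network with only $O(L\log n)$ wires. Hence each cover can be found in time $n^{o(L)}$. There are only $n^{o(L)}$ covers, so we can list them all.

\paragraph{Soundness from Inclusion--Exclusion:}
The Kikuchi certificate is sound because even powers of a symmetric matrix are positive semidefinite. Short covers offer no such positivity, so we argue differently. Suppose an assignment violates a small set $\cB$ of equations. Then the product of the right-hand sides on a cover is $(-1)^X$, where $X$ is the number of its equations in $\cB$. For $X\le t$, this is a polynomial of degree $t$ in the indicator of the cover. We take $t\approx L/\log n$, so that all sets of $t$ equations can be enumerated in time $2^{O(L)}$. We then certify two facts: almost no cover has $X>t$, whatever $\cB$ is, and the signs of the covers are nearly orthogonal to all monomials of degree at most $t$. Together they rule out the assignment.

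\paragraph{Patching a Few Equations:}
For large $\ell$, the second moment method does not show that many covers exist with high probability. We get around this by planting one cover and showing that most other covers barely touch it. This follows the planting trick of~\cite{AC08} and its use in~\cite{MNSZ22}. The algorithm guesses the few planted hyperedges that are touched. They multiply the signs of all the covers by one common unknown factor, which does not affect soundness.

Section~\ref{sec:planted} proves Theorem~\ref{thm:planted} from two lemmas about covers. Section~\ref{sec:covers} proves these lemmas, and Section~\ref{sec:refute} proves Theorem~\ref{thm:main}.

\section{Preliminaries}
Logarithms are in base $2$. We assume that $n$ is sufficiently large and that $\gamma<1$. Implicit constants may depend on $k,\gamma,\zeta,\eta$. ``With high probability'' means with probability $1-o(1)$. We write
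\[
\eps(z)=(\log\log z)^{5/2}/\sqrt{\log z}.
\]
A \emph{scope} is a tuple $C\in[n]^k$, and $x^C=\prod_{a}x_{C(a)}$. An \emph{equation} $e$ asserts $x^{C_e}=b_e$, where $b_e\in\{\pm1\}$.

\paragraph{Arrays and covers:}
Let $L$ be even. An \emph{array} consists of $L$ rows, each a list of scopes. A \emph{selection} $c$ picks one entry $c_i$ from each row $i$, and so writes a variable in each \emph{slot} $(i,a)\in[L]\times[k]$. A \emph{pairing} $\pi$ is a perfect matching of the slots. We call $(c,\pi)$ a \emph{cover} if paired slots receive equal variables. In that case the product of $x^C$ over the selected scopes is $1$ for every $x\in\{\pm1\}^n$. The \emph{overlap} of two selections is $\{i:c_i=c'_i\}$.

A pairing defines a $k$-regular multigraph on $[L]$. For $S\subseteq[L]$, let $\partial S$ be the number of its edges leaving $S$. A uniformly random pairing gives a simple graph with probability bounded away from zero~\cite{Bol80}. With high probability, a random simple $k$-regular graph is $k$-connected~\cite{Wor81} and has edge expansion bounded away from zero~\cite{Bol88}. This gives the following.

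\begin{fact}\label{fact:expand}
For each $k\ge3$ there is $h>0$ such that, for large even $L$, a fraction $p=\Omega(1)$ of all pairings satisfy $\partial S\ge\max(k,h|S|)$ whenever $1\le|S|\le L/2$.
\end{fact}

We call these pairings, and the covers that use them, \emph{expanding}. An expanding pairing has no loops.

\paragraph{Parameters:}
A \emph{random array} has $q$ independent uniform scopes in each row. We always take $L=2\lceil\ell\log\log\ell\rceil$ and $q=\Theta(m_\ell/L)$, and we put
\[
N=\frac nL,\qquad D=\frac q{N^{k/2}},\qquad \rho=\frac{2^{k/2}}D,\qquad \mu=q^L\,(kL-1)!!\;n^{-kL/2},\qquad \Time=n^{\eps(L)L}.
\]
Then $L\ge\log n$, $N\ge n^{\gamma/2}$ and $D=\Theta((\log\log\ell)^{k/2-1})$. In particular, $\rho=o(1)$. A random array has $\mu$ covers in expectation, of which $p\mu$ are expanding. Since
\begin{equation}\label{eq:df}
(kL/e)^{kL/2}\le(kL-1)!!\le(kL)^{kL/2},
\end{equation}
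we have $D^L\le\mu\le(k^{k/2}D)^L$. Thus $\mu$ and $2^{O(L)}$ are both at most $\Time$. Any running time $\Time^{O(1)}$ is within the bound~\eqref{eq:time}.

We use the following refutation algorithm, only at arities below $k$.

\begin{fact}[{\cite[Theorem 4.1]{HKM23}}]\label{fact:hkm}
Fix $r\ge3$, and let $2r\le\ell'\le n/8$ and $0<\delta<1/2$. Consider any $r$-uniform hypergraph with $m'\ge \Gamma^r n\log n\,(n/\ell')^{r/2-1}\delta^{-4}$ edges, where $\Gamma$ is an absolute constant, with independent uniform signs $b_C$. With high probability, an algorithm running in time $n^{O(\ell')}$ certifies that $\sum_Cb_Cx^C\le\delta m'$ for all $x\in\{\pm1\}^n$.
\end{fact}

\section{Algorithms for Planted XOR from Short Covers}\label{sec:planted}
This section uses two results from Section~\ref{sec:covers}. Lemma~\ref{lem:list} lists covers in time $\Time^{O(1)}$ each, and Lemma~\ref{lem:overlap} bounds their overlaps.

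\paragraph{Algorithm:}
Let $q=\lfloor m_\ell/(2L)\rfloor$. Fill rows $1,\dots,L-1$ with $q$ equations each, from the first half of the input. Given a \emph{query} $C\in[n]^k$, make $C$ the only entry of row $L$. Define
\[
Z(C)=\sum_{(c,\pi)\text{ expanding cover}}b(c),
\]
where $b(c)$ is the product of the right-hand sides of the $L-1$ selected equations. Draw $u\in[n]^{k-1}$ uniformly. For every $v\in[n]$, compute $Z(v,u)$ by listing covers, and let $\hat x_v\in\{\pm1\}$ be its sign, breaking ties arbitrarily. Abort if some query has more than $n^2\mu$ covers.

\textbf{Rounding}: Each equation $e$ in the second half of the input casts the vote $b_e\prod_{a\ge2}\hat x_{C_e(a)}$ for its first variable. Output the majority vote for each variable.

\begin{lemma}\label{lem:query}
For a uniformly random query $C$, we have $(x^*)^C Z(C)>0$ with high probability.
\end{lemma}
\begin{proof}
Let $\beta=2\eta$ and $W=(x^*)^CZ(C)$. Each expanding cover contributes to $W$ the product of the $L-1$ noise signs of its equations. Hence $\E W=\beta^{L-1}p\mu/q$.

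Two covers with overlap $S\ni L$ have noise products with correlation $\beta^{2(L-|S|)}$. Condition on an expanding $(c,\pi)$ being a cover. Since $\pi$ has no loops, the query is still uniform. So the expected number of expanding covers with overlap exactly $\{L\}$ is at most $p\mu/q$. For larger overlaps we apply Lemma~\ref{lem:overlap}, viewing $C$ as one entry of a full last row. With $\rho_1=\rho/\beta^2$, this gives
\begin{equation}\label{eq:second}
\frac{\E W^2}{(\E W)^2}\le1+\frac qp\,\max_{\pi\text{ expanding}}\ \sum_{S\supsetneq\{L\}}\rho_1^{|S|}N^{-\partial S/2}.
\end{equation}
Sets with $|S|>L/2$ contribute at most $(q/p)2^L\rho_1^{L/2}$. This is $o(1)$, because $q\le n^k\le2^{kL}$ and $\rho_1=o(1)$.

If $|S|\le L/2$, then the summand is a product over the connected components of $S$. A component of size $s$ has weight at most $\rho_1^sN^{-k/2}$. At most $(ek)^s$ connected sets of size $s$ contain a given vertex. Put $\theta=ek\rho_1=O(1/D)$. The upper bound on $\ell$ gives $L\le N^{k/2}$, so all possible components have total weight at most $2\theta LN^{-k/2}\le2\theta$. Either the component containing row $L$ has size at least two, or it is a singleton and some other component is present. So these sets contribute at most
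\[
\frac qp\,N^{-k/2}\left(2\theta^2e^{2\theta}+\theta\,(e^{2\theta}-1)\right)=O(D\theta^2)=o(1)
\]
to~\eqref{eq:second}. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planted}]
Testing whether a pairing is expanding takes time $2^{O(L)}$, so by Lemma~\ref{lem:list} the algorithm runs in time $\Time^{O(1)}$. The $n$ queries have $n\mu/q$ covers in expectation, so it aborts with probability at most $1/n$.

Let $\sigma=\prod_ax^*_{u_a}$. By Lemma~\ref{lem:query} and Markov's inequality, with high probability $\hat x$ agrees with $\sigma x^*$ in all but $o(n)$ coordinates. Condition on such an $\hat x$. The votes for a variable $v$ are independent, with mean
\[
\beta\,x^*_v\,(\langle\hat x,x^*\rangle/n)^{k-1}=(1-o(1))\,\beta\,\sigma^{k-1}x^*_v .
\]
With high probability, every variable receives $\Omega(m_\ell/n)=n^{\Omega(1)}$ votes. By Hoeffding's inequality and a union bound, the output is $\sigma^{k-1}x^*$ with high probability.
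\end{proof}

\section{Listing Covers and Bounding Their Overlaps}\label{sec:covers}

\subsection{Fast Contraction}
The next theorem is a weaker form of the contraction theorem of~\cite{Ope26}. The proof below uses the fact that parity on $H$ bits agrees on most inputs with a polynomial of degree about $\sqrt H$. This fact also underlies the non-rigidity theorem of Alman and Williams~\cite{AW17}.

\begin{theorem}[Fast Contraction]\label{thm:contract}
Let $g=2^H$ be sufficiently large and let $B\ge1$. Consider the complete directed graph, with loops, on $V=\F_2^H$. Each vertex has a table that accepts or rejects each labeling of its $g$ outgoing and $g$ incoming arcs by $B$-bit strings. The number of labelings of all arcs that are accepted by every vertex can be computed deterministically in time $2^{O(\eps(g)g^2B)}$.
\end{theorem}
\begin{proof}
Let $\Omega=V\times V\times[B]$ and $K=|\Omega|=g^2B$. For each $(u,\delta,i)\in\Omega$, vertex $u$ has an out-port and an in-port with this name. A one-bit wire joins out-port $(u,\delta,i)$ to in-port $(u+\delta,\delta,i)$. Let $x,y\in\{0,1\}^\Omega$ assign bits to the out-ports and in-ports, respectively. Let $\Phi(x,y)$ indicate that every vertex accepts the bits on its own ports. Let $\Delta_{x,y}$ be the $\Omega\times\Omega$ matrix with entries $\mathbf 1[x_\omega=y_{\omega'}]$. For a matrix $A$, define
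\[
F(A)=\sum_{x,y}\Phi(x,y)\det(A\circ\Delta_{x,y}),
\]
where $\circ$ is the entrywise product. The wiring is the permutation matrix $P=\bigoplus_{\delta,i}P_\delta$, where $P_\delta$ is translation by $\delta$ on $V$. So $F(P)$ is $\det(P)=\pm1$ times the number we want.

\emph{A curve through $P$.} Let $X_1,\dots,X_H$ be the translations by the standard basis vectors, and view $\delta$ as a subset of $[H]$. The $X_i$ have a common eigenbasis indexed by $\xi\in\{\pm1\}^H$. In it, $X_i$ has eigenvalue $\xi_i$ and $P_\delta$ has eigenvalue $\prod_{i\in\delta}\xi_i$. The latter is a function of $\sum_{i\in\delta}\xi_i$.

Put $d=\lceil2\sqrt{H\log H}\rceil$. When $|\sum_{i\in\delta}\xi_i|\le d$, this sum takes at most $d+1$ values. So there is a polynomial $\psi_\delta$ of degree at most $d$ with $\psi_\delta(\sum_{i\in\delta}\xi_i)=\prod_{i\in\delta}\xi_i$ for all such $\xi$. By Hoeffding's inequality, at most $g/H$ vectors $\xi$ are excluded.

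Let $r=\lceil\log H\rceil$ and $s=\lfloor H/r\rfloor$. Choose disjoint sets $I_1,\dots,I_s\subseteq[H]$ of size $r$. Put $\lambda_i(z)=1-z/\theta$ for $i\in I_\theta$, and $\lambda_i(z)=1$ for the remaining $i$. Define
\[
Q(z)=\bigoplus_{\delta,i}\psi_\delta\Big(\sum_{a\in\delta}\lambda_a(z)X_a\Big),\qquad E=P-Q(0),\qquad f(z)=F(Q(z)+E).
\]
Then $\mathrm{rank}(E)\le K/H$, $f(0)=F(P)$ and $\deg f\le Kd$. Let $\nu=\lfloor Kd/s\rfloor+1$. By Hermite interpolation, it suffices to compute $f(\theta+\tau)$ modulo $\tau^\nu$ for each $\theta\in[s]$.

\emph{Expanding at $\theta$.} Group the vertices, with their ports, into $2^r\ge H$ classes according to their bits in $I_\theta$. The matrix $Q(\theta)$ involves no $X_a$ with $a\in I_\theta$, so it is block diagonal with respect to these classes. Write $Q(\theta+\tau)+E=Q(\theta)+Y(\tau)$, so that $Y(0)=E$. Then
\begin{multline*}
\det\big((Q(\theta)+Y(\tau))\circ\Delta_{x,y}\big)\\
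=\sum_{|U|=|U'|}\pm\det\big((Y(\tau)\circ\Delta_{x,y})[U,U']\big)\,\det\big((Q(\theta)\circ\Delta_{x,y})[\overline U,\overline{U'}]\big),
\end{multline*}
where the sign depends only on $U,U'\subseteq\Omega$.

Up to reordering, $E\circ\Delta_{x,y}$ is a direct sum of two submatrices of $E$, one for each bit value. So its rank is at most $2K/H$. By multilinearity in the rows, the first determinant vanishes at $\tau=0$ to order at least $|U|-2K/H$. Modulo $\tau^\nu$, we therefore need only the terms with
\[
|U|\le M:=\nu+2K/H=\Theta\big(K(\log H)^{3/2}/\sqrt H\big).
\]

Enumerate $U$, $U'$ and the bits $x_U,y_{U'}$. There are at most $(2eK/M)^{2M}=2^{O(\eps(g)K)}$ choices. For each choice, the first determinant is a known polynomial in $\tau$. The second is zero unless every class has equally many rows and columns left. Otherwise it is a product of one determinant per class, up to a sign that depends only on $U,U'$. The function $\Phi$ is also a product over classes. So the sum over the remaining bits of $x,y$ factors over the classes. Each factor has at most $2^{2K/H}$ terms, and we compute it directly. All numbers involved are rationals with $\mathrm{poly}(K)$ bits.
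\end{proof}

\subsection{Listing Covers by Routing}

\begin{lemma}[Listing]\label{lem:list}
Given any array with $L$ rows of length at most $n^k$, and an integer $M\ge1$, we can list all its covers, or $M$ of them if there are more, in deterministic time $M\cdot\Time^{O(1)}$.
\end{lemma}
\begin{proof}
Call a selection \emph{even} if it writes every variable in an even number of slots. We first show how to decide whether an even selection exists, using a three-stage network in the manner of Clos~\cite{Clo53}.

Let $a$ be the least multiple of $2k$ with $a^2\ge kL$. There are three layers of $a$ nodes each. Every node sends one symbol from $\{0\}\cup[n]$ to every node of the next layer. Distribute the rows among the nodes of the first layer, at most $a/k$ to each.
\begin{itemize}
\item A node in the first layer accepts if its $a$ outputs are, in some order, the entries of one scope from each of its rows, padded with zeros.
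\item A node in the second layer accepts if its outputs are a rearrangement of its inputs.
\item A node in the third layer accepts if every symbol occurs an even number of times among its inputs.
\end{itemize}
If all nodes accept, then the scopes used by the first layer form an even selection.

Conversely, take an even selection. The number $a^2-kL$ of zeros is even, so all $a^2$ symbols can be split into equal pairs. Assign $a/2$ pairs to each node of the third layer. Joining the source of each symbol to its destination gives an $a$-regular bipartite multigraph. By K\H{o}nig's theorem, it splits into $a$ perfect matchings. Route the $i$th matching through the $i$th node of the second layer. Then all nodes accept.

Embed this network in the graph of Theorem~\ref{thm:contract}, with $3a\le g<6a$ and $B=\lceil\log(n+1)\rceil$. The tables ignore unused arcs and can be built in time $n^{O(a)}=n^{O(\sqrt L)}$. Since $g=\Theta(\sqrt L)$, the decision takes time $\Time^{O(1)}$.

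Now fix the selection row by row in a depth-first search, using this test to avoid dead ends. Each new even selection costs at most $Ln^k$ tests. Its compatible pairings can be listed with polynomial delay, and there is at least one.
\end{proof}

\subsection{Overlaps in a Random Array}

\begin{lemma}[Overlap Bound]\label{lem:overlap}
Fix a selection $c$ and a pairing $\pi$, and condition a random array on $(c,\pi)$ being a cover. For each $S\subseteq[L]$, the expected number of covers whose overlap with $c$ is exactly $S$ is at most
\[
\mu\,\rho^{|S|}N^{-\partial S/2},
\]
where $\partial S$ is taken with respect to $\pi$.
\end{lemma}
\begin{proof}
Let $\pi_S$ consist of the $a=(k|S|-\partial S)/2$ pairs of $\pi$ that lie inside $S\times[k]$. Fix one of the at most $q^{L-|S|}$ selections $c'$ with overlap $S$. The variables that $c'$ writes in the slots are uniform, subject only to the $a$ equalities in $\pi_S$. For a pairing $\pi'$, let $\mathrm{cyc}(\pi')$ be the number of alternating cycles in $\pi_S\cup\pi'$, counting a shared pair as a cycle. Each cycle makes exactly one equality of $\pi'$ redundant. So $(c',\pi')$ is a cover with probability $n^{-kL/2+\mathrm{cyc}(\pi')}$. The expectation in the statement is therefore at most $\mu q^{-|S|}\E_{\pi'}n^{\mathrm{cyc}(\pi')}$, for uniform $\pi'$.

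Take a pair $\{s,s'\}\in\pi_S$ and reveal the partner $s''$ of $s$ in $\pi'$. With probability $1/(kL-1)$ we have $s''=s'$, which closes a cycle. Otherwise, if $s''$ lies in a pair $\{s'',s'''\}\in\pi_S$, replace these two pairs by $\{s',s'''\}$. If it does not, discard $\{s,s'\}$. In all cases, deleting $s$ and $s''$ leaves the same problem with $a-1$ pairs on $kL-2$ slots. Hence
\[
\E_{\pi'}n^{\mathrm{cyc}(\pi')}=\prod_{i=0}^{a-1}\Big(1+\frac{n-1}{kL-1-2i}\Big)\le\prod_{i=0}^{a-1}\frac{2n}{kL-1-2i}\le(2N)^a.
\]
The last step holds because the denominators are the $a$ largest factors of $(kL-1)!!$. By~\eqref{eq:df}, their geometric mean is at least $kL/e\ge L$. Finally, $q=DN^{k/2}$ gives $q^{-|S|}(2N)^a\le\rho^{|S|}N^{-\partial S/2}$.
\end{proof}

Let $R=\lceil k/h\rceil$. Call $J\subseteq[L]$ \emph{$\pi$-scattered} if its elements are at pairwise distance more than $2R$ in the graph of $\pi$. A ball of radius $2R$ has at most $k^{2R+1}$ vertices. So, choosing greedily, any set of at least $k^{2R+1}j$ rows contains a $\pi$-scattered set of size $j$.

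\begin{lemma}[Scattered Sets Have Large Boundary]\label{lem:scattered}
Let $\pi$ be expanding and let $J$ be $\pi$-scattered. If $J\subseteq S$ and $|S|\le L/2$, then $\partial S\ge k|J|$.
\end{lemma}
\begin{proof}
The boundary is additive over the connected components of $S$, so we may assume that $S$ is connected. If $|J|\le1$, the claim is immediate from the definition of expanding. Otherwise, each element of $J$ starts a path inside $S$ of length more than $2R$. So at least $R$ vertices of $S$ lie within distance $R$ of it. These neighborhoods are disjoint, which gives $\partial S\ge h|S|\ge hR|J|\ge k|J|$.
\end{proof}

\section{Refuting Random $k$-SAT}\label{sec:refute}
We first prove the analog of Theorem~\ref{thm:main} for XOR, and then apply the XOR principle.

\begin{theorem}[Theorem~\ref{thm:main} for XOR]\label{thm:xor}
Let $k,\gamma,\zeta,\ell$ be as in Theorem~\ref{thm:main}. There is a deterministic algorithm that takes $m=m_\ell$ equations and runs in time $\Time^{O(1)}$. If it accepts, then every assignment violates more than $n^{-\zeta}m$ equations. If the scopes and right-hand sides are independent and uniform, then it accepts with high probability.
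\end{theorem}
\begin{proof}
Let $q=\lfloor m/L\rfloor+1$. Arrange the input in $L$ rows of $q-1$ equations each, ignoring any left over. Set
\[
\alpha=\max\Big(\frac{16}\zeta,\frac8{h\gamma}\Big),\qquad j=\Big\lceil\frac{\alpha L}{\log n}\Big\rceil,\qquad t=k^{2R+1}j,\qquad \Lambda=8^L\mu N^{-kj/2}.
\]
Since $L\ge\log n$, we have $t\le L$ and $n^t=2^{O(L)}$.

A \emph{patch} is a set $S_0$ of at most $j$ rows, together with an arbitrary scope for each of them. In the \emph{patched array}, each row of $S_0$ is replaced by that single scope. For a selection $c$ of the patched array, let $E(c)$ be the set of input equations that it selects, and let $b(c)=\prod_{e\in E(c)}b_e$.

Call an expanding cover $(c,\pi)$ of an array \emph{light} if the following two conditions hold.
\begin{itemize}
\item[(L1)] For every $\pi$-scattered set $J$ of size $j$, at most $\Lambda$ covers of the array agree with $c$ on $J$.
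\item[(L2)] At most $\rho^{L/2}\mu$ covers of the array have selection $c$.
\end{itemize}

\paragraph{Algorithm:}
For each patch, list the covers of the patched array, skipping the patch if there are more than $4^L\mu$. Let $\cC$ be the set of light covers. Accept if, for some patch,
\begin{equation}\label{eq:test}
|\cC|\ge4^{-L}\mu\qquad\text{and}\qquad\sum_{|T|\le t}\ \Big|\sum_{(c,\pi)\in\cC:\ T\subseteq E(c)}b(c)\Big|\le4^{-L}|\cC|,
\end{equation}
where $T$ ranges over sets of input equations. There are $2^{O(L)}$ patches, sets $J$ and sets $T$. By Lemma~\ref{lem:list}, the running time is $\Time^{O(1)}$.

\paragraph{Soundness:}
This part uses no randomness. Suppose that \eqref{eq:test} holds for some patch, and that an assignment $x$ violates only a set $\cB$ of at most $n^{-\zeta}m$ equations. Let $X(c)=|E(c)\cap\cB|$, and let $\sigma$ be the product of $x^C$ over the scopes $C$ of the patch. For every cover,
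\begin{equation}\label{eq:sign}
b(c)=\sigma\,(-1)^{X(c)}.
\end{equation}

If $(c,\pi)\in\cC$ has $X(c)>t$, then it selects $j$ equations of $\cB$ in a $\pi$-scattered set of rows. By (L1), each set of $j$ equations arises in this way for at most $\Lambda$ covers. Using $m\le Lq=LDN^{k/2}$ and $DL/j=n^{o(1)}$, the number of such covers is at most
\[
\binom{|\cB|}j\Lambda\le8^L\mu\Big(\frac{e\,n^{-\zeta}DL}j\Big)^j\le8^L\mu\,n^{-\zeta j/2}\le2^{-5L}\mu\le8^{-L}|\cC|.
\]

Let $\phi(X)=\sum_{i=0}^t(-2)^i\binom Xi$. Then $\phi(X)=(-1)^X$ for $0\le X\le t$, and $|\phi(X)|\le3^L$ for $0\le X\le L$. By~\eqref{eq:sign},
\[
\Big|\sum_{(c,\pi)\in\cC}b(c)\,\phi(X(c))\Big|\ge|\cC|-(1+3^L)\,8^{-L}|\cC|\ge\frac{|\cC|}2 .
\]
On the other hand, $\phi(X(c))$ is the sum of $(-2)^{|T|}$ over all $T\subseteq E(c)\cap\cB$ with $|T|\le t$. So by~\eqref{eq:test}, the left-hand side is at most $2^t4^{-L}|\cC|\le2^{-L}|\cC|$. This is a contradiction.

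\paragraph{Completeness:}
We will prove the following claim, which involves only the scopes.

\begin{claim}\label{claim:patch}
With high probability, there is a patch whose patched array has at most $4^L\mu$ covers, of which at least $4^{-L}\mu$ are light.
\end{claim}

Fix the scopes and such a patch. The right-hand sides are still independent and uniform. So $\E[b(c)b(c')]=0$ for distinct selections $c,c'$. By (L2), each inner sum in~\eqref{eq:test} has second moment at most
\[
|\cC|\,\rho^{L/2}\mu\le4^L\rho^{L/2}|\cC|^2 .
\]
There are $2^{O(L)}$ sets $T$, and $\rho=o(1)$. Hence the outer sum has expectation at most $2^{O(L)}\rho^{L/4}|\cC|\le8^{-L}|\cC|$. By Markov's inequality, the algorithm accepts with high probability.

\begin{proof}[Proof of claim]
Choose a uniform selection $c^*\in[q]^L$ and a uniform expanding pairing $\pi^*$. Draw a random array $\cA$, with rows of length $q$, conditioned on $(c^*,\pi^*)$ being a cover. Deleting the entries selected by $c^*$ leaves $q-1$ independent uniform scopes in each row. We identify these with the input.

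Let $Z(\cA)$ be the number of expanding covers of $\cA$, and let $\Pr_0$ be the law of an unconditioned random array. A triple $(\cA,c^*,\pi^*)$ has probability $\Pr_0(\cA)/(p\mu)$ if $(c^*,\pi^*)$ is an expanding cover of $\cA$, and probability zero otherwise. This has two consequences.
\begin{itemize}
\item[(a)] $Z(\cA)<\mu/L$ with probability at most $1/(pL)=o(1)$.
\item[(b)] Given $\cA$, the pair $(c^*,\pi^*)$ is uniform among the expanding covers of $\cA$.
\end{itemize}

\emph{Many covers are light.} Fix a $\pi^*$-scattered set $J$ of size $j$. We sum Lemma~\ref{lem:overlap} over $S\supseteq J$, using Lemma~\ref{lem:scattered} when $|S|\le L/2$. The expected number of covers that agree with $c^*$ on $J$ is at most
\[
2^L\mu\,\big(N^{-kj/2}+\rho^{L/2}\big)\le2^{L+1}\mu N^{-kj/2},
\]
because $N^{kj/2}=2^{O(L)}$ and $\rho=o(1)$. By Markov's inequality and a union bound over $J$, the planted cover violates (L1) with probability at most $2^{1-L}$. By Lemma~\ref{lem:overlap} with $S=[L]$, it violates (L2) with probability at most $\rho^{L/2}$. By (b), the expected fraction of expanding covers of $\cA$ that are not light is therefore $o(1)$. Together with (a), this shows that $\cA$ has at least $\mu/(2L)$ light covers with high probability.

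\emph{Few covers have a large overlap with $c^*$.} We have $\partial S\ge hj$ whenever $j<|S|\le L/2$. Also, $N^{-hj/2}\le2^{-h\gamma\alpha L/4}\le4^{-L}$. By Lemma~\ref{lem:overlap}, the expected number of covers whose overlap with $c^*$ has more than $j$ rows is at most
\[
2^L\mu\,\big(N^{-hj/2}+\rho^{L/2}\big)\le2^{1-L}\mu .
\]
With high probability there are at most $\mu/(4L)$ of them. The same lemma bounds the expected total number of covers by $2^L\mu$, so with high probability $\cA$ has at most $4^L\mu$ covers.

\emph{Choosing the patch.} At least $\mu/(4L)$ light covers of $\cA$ have an overlap with $c^*$ of size at most $j$. So some set $S_0$ with $|S_0|\le j$ is the exact overlap of at least $2^{-L}\mu/(4L)\ge4^{-L}\mu$ of them. Patch the rows of $S_0$ with the planted scopes. The covers of the patched array are exactly the covers of $\cA$ whose overlap with $c^*$ is $S_0$. The counts in (L1) and (L2) can only decrease when we pass to this subfamily, so its light members remain light.
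\end{proof}
This completes the proof of Theorem~\ref{thm:xor}.
\end{proof}

It remains to control the terms of degree below $k$ in a clause. For these, the known algorithms have a polynomial factor to spare.

\begin{lemma}[Lower-Order Terms]\label{lem:lower}
There is $\kappa=\kappa(k,\gamma)>0$ such that the following holds for $1\le r\le k-1$. Given $m=m_\ell$ independent uniform pairs $(C_e,s_e)\in[n]^r\times\{\pm1\}$, with high probability we can certify in time $\Time^{O(1)}$ that $\sum_es_ex^{C_e}\le n^{-\kappa}m$ for all $x\in\{\pm1\}^n$.
\end{lemma}
\begin{proof}
Let $d_1=n^{\lfloor r/2\rfloor}$ and $d_2=n^{\lceil r/2\rceil}$. Suppose first that $m\ge d_2n^{\gamma/2}$, which always holds when $r\le2$. Flatten the sum into a $d_1\times d_2$ matrix $A$, so that it is at most $\sqrt{d_1d_2}\,\|A\|_2$ for every $x$. By the matrix Bernstein inequality~\cite{Tro15}, with high probability $\|A\|_2=O(\sqrt{m\log n/d_1}+\log n)$. The resulting bound is
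\[
O\big(\sqrt{md_2\log n}+d_2\log n\big)\le n^{-\gamma/5}m.
\]

Otherwise $r\ge3$ and $m\le n^{r-1/2}$. Discard every tuple that repeats a variable or has the same underlying set as another tuple, and bound its term by $1$. The expected fraction discarded is $O(n^{-1/2})$, so with high probability it is at most $n^{-1/4}$. Apply Fact~\ref{fact:hkm} to the remaining tuples, with $\ell'=\lceil\ell/\log\ell\rceil$ and $\delta=n^{-\gamma/10}$. As $r\le k-1$, the number of edges that it requires is at most
\[
m\,(\ell/n)^{1/2}\,n^{2\gamma/5}\,\mathrm{polylog}(n)\le m/2 .
\]
Its running time is $n^{O(\ell/\log\ell)}\le\Time^{O(1)}$. So any $\kappa<\gamma/10$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Decreasing $\zeta$ only strengthens the theorem, so assume that $\zeta<\kappa$. Write the value of the $a$th literal of clause $e$ as $y_{e,a}=s_{e,a}x_{C_e(a)}$, where $+1$ means false. If $x$ violates $u$ clauses, then
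\begin{equation}\label{eq:clauses}
\sum_e\prod_{a=1}^k(1+y_{e,a})=2^ku .
\end{equation}
For each nonempty $I\subsetneq[k]$, use Lemma~\ref{lem:lower} to certify that $-\sum_e\prod_{a\in I}y_{e,a}\le n^{-\kappa}m$ for all $x$. Run the algorithm of Theorem~\ref{thm:xor}, with parameter $\zeta/2$, on the equations $x^{C_e}=b_e$, where $b_e=-\prod_as_{e,a}$. Accept if all these calls succeed. For a random formula, each call receives a uniformly random instance, so we accept with high probability. The total time is $\Time^{O(1)}$.

Suppose that we accept. Expanding~\eqref{eq:clauses} gives, for every $x$,
\[
\sum_e\big(1-b_ex^{C_e}\big)\le2^k\big(u+n^{-\kappa}m\big).
\]
The left-hand side is twice the number of violated equations, so it exceeds $2n^{-\zeta/2}m$. Hence $u\ge n^{-\zeta}m$.
\end{proof}

\end{document}
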